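\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\l}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\D}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\bP}{\bar P}
\newcommand{\tP}{\tilde P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\title{Compressible Euler flow with bounded vorticity in $2+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Yudovich's theorem, locally in time, to the isentropic compressible Euler equations in the plane. The sound waves keep their Sobolev regularity although the velocity need not be Lipschitz. We also show that solutions with data of size $\epsilon$ exist up to time $\epsilon^{-7/6}$, and up to time $\epsilon^{-\gamma}$ for every $\gamma<5/4$ if the data are smooth. The proofs use frequency cutoffs transported along acoustic rays, and a trilinear estimate for the interaction of the vorticity with two sound waves.
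\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with ideal compressible flows in the plane whose vorticity is merely bounded. The problem lies between two classical ones, and we begin by writing down all three. With $D_t=\p_t+v\cdot\nabla$, the first is the incompressible Euler equation
\begin{equation}\label{inc}
D_t\omega=0,\qquad \omega=\p_1v_2-\p_2v_1,\qquad \dv v=0 .
\end{equation}
The second is the quasilinear wave equation
\begin{equation}\label{pot}
g^{ij}(\p\phi)\,\p_i\p_j\phi=0
\end{equation}
for the potential of an irrotational compressible flow. Both kinds of motion are present in the isentropic Euler system
\begin{equation}\label{euler}
D_t\rho+\rho\dv v=0,\qquad \rho D_tv+\nabla p(\rho)=0,\qquad (\rho,v)(0)=(\rho_0,v_0).
\end{equation}
Here $p$ is smooth, $p'>0$, and we normalize $p'(1)=1$. We use the enthalpy, the sound speed and the divergence,
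\[
h=\int_1^\rho \frac{p'(r)}{r}\,dr,\qquad c=c(h)=\sqrt{p'(\rho)},\qquad \theta=\dv v .
\]

For \eqref{inc}, Yudovich \cite{Y} proved existence and uniqueness of solutions with bounded vorticity. This class contains all vortex patches, and in general its velocities are only log-Lipschitz. For \eqref{pot}, the Strichartz estimates of Tataru \cite{T} give local well-posedness with $\p\phi\in H^s$ for $s>\frac{11}6$, and Smith-Tataru \cite{ST} reach $s>\frac74$.

For \eqref{euler} the classical theory \cite{K,M} requires $(h,v)\in H^s$ with $s>2$. Rougher sound waves in the presence of vorticity were treated by Disconzi-Luo-Mazzone-Speck \cite{DLMS}, Wang \cite{W} and Andersson-Zhang \cite{AZ} in three dimensions, and by Zhang \cite{Z} in two. In all results of this kind known to us the vorticity is continuous. Jumps of the gradient are allowed in \cite{Sa}, for piecewise smooth data subject to compatibility conditions. In their study of the incompressible limit, Dutrifoy-Hmidi \cite{DH} reach Yudovich solutions from regularized data. Our first result needs no regularity of the vorticity.

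\begin{theorem}\label{main}
Let $\frac{11}6<s<2$. Assume that $M^{-1}\le\rho_0\le M$, $\nabla v_0\in L^2(\R^2)$ and
\begin{equation}\label{data}
\|h_0\|_{H^s}+\|\theta_0\|_{H^{s-1}}+\|v_0\|_{L^\infty}+\|\omega_0\|_{L^2\cap L^\infty}\le M .
\end{equation}
Then \eqref{euler} is well-posed on an interval $[0,T]$, $T=T(M)>0$. The solution has bounded $\rho$, $\rho^{-1}$ and $v$, and
\[
(h,\theta)\in C(H^s\times H^{s-1}),\qquad \omega\in L^\infty(L^2\cap L^\infty),\qquad (\nabla h,\theta)\in L^4L^\infty .
\]
\end{theorem}

Well-posedness has the following meaning. Uniqueness holds among all solutions with
\begin{equation}\label{class}
\rho,\rho^{-1},v\in L^\infty,\qquad h,\nabla h,\nabla v\in L^\infty L^2,\qquad \theta\in L^1L^\infty .
\end{equation}
If a sequence of data obeys the hypotheses, with $(h_0^k,\theta_0^k)\to(h_0,\theta_0)$ in $H^s\times H^{s-1}$ and $v_0^k-v_0\to0$ in $L^2$, then the solutions converge in the same sense, uniformly on $[0,T]$. For example, one may take $\rho_0=1$, $\theta_0=0$, and for $\omega_0$ the characteristic function of any bounded measurable set.

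The second result concerns the lifespan for data of size $\epsilon$. For smooth localized data which are irrotational or rotationally symmetric, solutions exist for a time of order $\epsilon^{-2}$, see Alinhac \cite{A} and Sideris \cite{Si}. For general vorticity the energy method gives $\epsilon^{-1}$. The best improvement we know of is $\epsilon^{-1}\log\log\epsilon^{-1}$, see \cite{DH}. It reflects the double exponential bound for the derivatives of $\omega$. Since we never differentiate $\omega$, we can gain a power.

\begin{theorem}\label{long}
Let $\frac{11}6<s<2$ and $\gamma<\frac14+\frac s2$. If
\[
\|h_0\|_{H^s}+\|\theta_0\|_{H^{s-1}}+\|v_0\|_{L^2}+\|\omega_0\|_{L^2\cap L^\infty}\le\epsilon
\]
and $\epsilon$ is small enough, then the solution exists on $[0,\epsilon^{-\gamma}]$, and the same norm stays $O(\epsilon)$ there. If $(h_0,v_0)\in H^k$ for some $k\ge3$, the solution remains in $H^k$ on this interval.
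\end{theorem}

Thus $\gamma=\frac76$ is always allowed, and for smooth data so is every $\gamma<\frac54$. One consequence is the incompressible limit for Yudovich data, with no regularization.

\begin{corollary}\label{limit}
Let $(h_0,v_0)$ have finite norm in Theorem~\ref{long}, let $v$ be the velocity of the solution with data $(\epsilon h_0,\epsilon v_0)$, and set $v^\epsilon(t)=\epsilon^{-1}v(t/\epsilon)$. Then for every $T_0$, as $\epsilon\to0$, $v^\epsilon$ converges weakly-$*$ in $L^\infty(0,T_0;H^1)$ to the Yudovich solution of \eqref{inc} with initial vorticity $\omega_0$.
\end{corollary}

We do not claim that the exponents $\frac{11}6$ and $\frac54$ are optimal. Both come from the Strichartz estimates for Lipschitz metrics.

The main difficulty is that log-Lipschitz coefficients normally cause a loss of derivatives which grows with time. This happens for transport equations \cite{BC} and for wave equations \cite{CL}. Such a loss would rule out Theorem~\ref{main} in a fixed space, and for small data it would use up all the available regularity in a time $O(\epsilon^{-1})$.

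The loss comes from the interaction of two high frequency sound waves with the lower frequencies of $\nabla v$. We handle it with the idea which Geba-Tataru \cite{GT} introduced for the high-low-high interactions of semilinear waves on a rough background. They use phase space cutoffs transported by the Hamilton flow. Away from resonance they write the low frequency factor as a derivative along the rays of the two high frequency factors, and integrate by parts. The resonant part is estimated directly.

In our problem the rays are given by
\[
\dot x=v+c\,\hat\xi,\qquad \dot\xi_j=-\p_jv\cdot\xi-|\xi|\p_jc,\qquad \hat\xi=\xi/|\xi| .
\]
Since $D_tv=-\nabla h$, along a ray we have
\begin{equation}\label{idea}
\p_jv\cdot\xi=\frac{|\xi|}{c}\Big(\frac{d}{dt}v_j+\p_jh\Big)+(\p_jv_k-\p_kv_j)\,\xi_k .
\end{equation}
So the unbounded part of $\nabla v$ is a derivative along the ray, and the resonant part is the vorticity itself. We integrate \eqref{idea} one dyadic scale at a time, by a product construction modelled on those of Tao \cite{Tao} and Ai-Ifrim-Tataru \cite{AIT}. The outcome is a Doppler shifted frequency which is almost conserved. For small data the remaining interactions are removed by a modified energy, as in \cite{HITW}.

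The argument then closes with three estimates, each controlled by the time integral of a quantity $B$ which is essentially $\|(\nabla h,\theta)\|_{L^\infty}$. They are the transport bound
\begin{equation}\label{vort}
\|\omega(t)\|_{L^p}\le\|\omega_0\|_{L^p}\exp\int_0^t\|\theta\|_{L^\infty}\,dt',\qquad 2\le p\le\infty,
\end{equation}
the Strichartz estimate \eqref{str}, and the energy estimate \eqref{key}.

The article is organized as follows. In Section~\ref{secvar} we derive a frequency localized system for $(h,\theta)$. In Section~\ref{secstr} we prove \eqref{str} and reduce the theorems to \eqref{key}. Section~\ref{secdop} contains the construction of the transported cutoffs, and Section~\ref{seckey} the proof of \eqref{key}.

\section{The acoustic variables}\label{secvar}

We fix $s\in(\frac{11}6,2)$ and set $\delta=(2-s)/2$. Except in the limiting arguments of Section~\ref{secstr}, solutions are smooth, that is $(h,v)\in C([0,T];H^k)$ for all $k$. The spatial gradient is $\nabla$, the space-time gradient is $\p$, and $\|\cdot\|_p$ is the norm of $L^p(\R^2)$.

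We use a Littlewood-Paley decomposition $1=\sum_{\l\ge1}P_\l$, where for dyadic $\l\ge2$ the symbol of $P_\l$ is $\varphi(|\xi|/\l)$, with $\varphi$ real and supported in $[\frac12,2]$. We write $f_\l=P_\l f$, $P_{<\l}=\sum_{\mu<\l}P_\mu$ and $P_{\ge\l}=1-P_{<\l}$. In particular $P_{<\l}=0$ if $\l\le1$.

From \eqref{euler} we get $D_tv=-\nabla h$ and
\begin{equation}\label{sys}
D_th=-c^2\theta,\qquad D_t\theta=-\Delta h-\tr(\nabla v)^2,\qquad D_t\omega=-\theta\omega .
\end{equation}
The last equation gives \eqref{vort}. We split $v=v^r+v^a$ into its rotational and acoustic parts, with $\dv v^r=0$, and set
\[
S=\nabla v^r,\qquad Y=\nabla v^a=\nabla^2\Delta^{-1}\theta .
\]
Thus $S$ is a singular integral of $\omega$.

\begin{definition}
A solution has amplitude $\al$ if for all $t\in[0,T]$
\begin{equation}\label{amp}
\|h\|_{H^{11/6}}+\|\theta\|_{H^{5/6}}+\|v\|_\infty+\|\omega\|_{L^2\cap L^\infty}\le\al ,
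\end{equation}
and one of the following holds:

(L) $\al\ge1$ and $\al^{-1}\le\rho\le\al$;

(S) $\al\ll1$ and $\|v\|_2\le\al$.
\end{definition}

From now on the solution has amplitude $\al$. Implicit constants may depend on $\al$ in case (L), but not in case (S). We introduce the time dependent quantities
\[
B=\sum_\l\|(\nabla h_\l,Y_\l)\|_\infty,\qquad e_\l=\l^s\|h_\l\|_2+\l^{s-1}\|\theta_\l\|_2,
\]
\[
e^*_\l=\al\l^{-\delta}+\sum_\mu\min\Big\{\frac\mu\l,\frac\l\mu\Big\}^{\delta}e_\mu .
\]
Then $e_\mu^*\le\max\{\mu/\l,\l/\mu\}^\delta e_\l^*$, and
\begin{equation}\label{env}
\mu\|P_{\ge\mu}h\|_2+\|P_{\ge\mu}(\nabla h,\theta)\|_2+\mu^{-1}\|\nabla P_{<\mu}(\nabla h,\theta)\|_2+\al\mu^{-1}\lesssim\mu^{1-s}e_\mu^* .
\end{equation}

\begin{lemma}\label{basic}
a) We have $\|(\nabla h,S,Y)\|_p\lesssim\al$ for $2\le p\le12$, $\|\p h\|_\infty\lesssim B$, and
\[
\|v_\nu\|_\infty\lesssim\al\nu^{-\frac56},\qquad \|\p v_\nu\|_\infty\lesssim\al+B,\qquad \|D_tP_{<\nu}v\|_\infty\lesssim\al^2+B .
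\]

b) For $\nu\ge2$, and in case (S) also for $\nu=1$,
\[
\|v^r_\nu\|_\infty\lesssim\al\nu^{-1},\qquad \|\p_tv^r_\nu\|_\infty\lesssim\al^2 .
\]

c) If $\|g\|_\infty+\|\nabla g\|_4\lesssim\al$ and $W=(\nabla h,\theta)$, then
\begin{equation}\label{prod}
\|P_\mu(gW)\|_2\lesssim\al\mu^{1-s}e_\mu^* .
\end{equation}
Moreover $\|P_{\ge\mu}(c^2)\|_2\lesssim\mu^{-s}e_\mu^*$ for $\mu\ge2$.

d) The functions $Z^\pm=\theta\pm i|D|h$ satisfy
\begin{equation}\label{flat}
\|(\p_t\pm i|D|)Z^\pm_\mu\|_2\lesssim\al\mu^{2-s}e_\mu^* .
\end{equation}
\end{lemma}

\begin{proof}
a) The $L^p$ bounds follow from $H^{5/6}\subset L^{12}$. Hence $v$ and $h$ are H\"older continuous of order $\frac56$, with constant $O(\al)$. The bound for $\p h$ comes from \eqref{sys}, and the one for $\nabla v_\nu$ from $\nabla v_\nu=S_\nu+Y_\nu$. If $P$ is $P_\nu$ or $P_{<\nu}$, with kernel $K$, then
\[
D_tPv=-P\nabla h+\int K(y)\,(v(x)-v(x-y))\cdot\nabla v(x-y)\,dy .
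\]
The integral is at most $C\al\||y|^{5/6}K\|_{12/11}\|\nabla v\|_{12}\lesssim\al^2$. This gives the bounds for the time derivatives.

b) We use $\p_t\omega=-\dv(v\omega)$, together with Bernstein's inequality if $\nu=1$.

c) The left side of \eqref{prod} is bounded by $\|gP_{\ge\mu}W\|_2+\mu^{-1}\|\nabla(gP_{<\mu}W)\|_2$. Similarly, after extending $c$ smoothly beyond the range of $h$,
\[
\|P_{\ge\mu}(c^2)\|_2\lesssim\|P_{\ge\mu}h\|_2+\mu^{-2}\|\nabla^2[c^2(P_{<\mu}h)]\|_2 .
\]
In both cases we conclude by \eqref{env} and the $L^4$ bounds in (a).

d) We apply \eqref{prod} and $\|\nabla v\|_4^2\lesssim\al^2$ to
\[
\p_th+\theta=-v\cdot\nabla h-(c^2-1)\theta,\qquad \p_t\theta+\Delta h=-\dv(v\theta)+\theta^2-\tr(\nabla v)^2 .\qedhere
\]
\end{proof}

We also need the commutator estimate
\begin{equation}\label{comm}
\|[v\cdot\nabla,P]f\|_p\lesssim\|\nabla v\|_{2p}\|f\|_{2p},\qquad 1<p<\infty .
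\end{equation}
For $P=\chi(D/\l)$ with $\chi\in C_c^\infty$ it holds uniformly in $\l$, as one sees by integrating by parts in the kernel. If the symbol of $P$ is smooth and homogeneous of degree zero, it is Calder\'on's theorem \cite{C}. It therefore holds for products of such multipliers.

We now fix a large frequency $\l$ and a dyadic parameter $\kappa\le2^{-10}$, with $\kappa=2^{-10}$ in case (L). Set
\[
\tP=\sum_{\l/4\le\mu\le4\l}P_\mu,\qquad \bP=\sum_{\l/16\le\mu\le16\l}P_\mu,\qquad f_<=P_{<2^{-10}\l}f,\qquad f_\ge=f-f_< .
\]
The rotational part of the velocity is truncated at the frequency $\Lambda=\kappa\l$:
\[
v^\flat=P_{<\Lambda}v,\qquad v^\sharp=P_{\ge\Lambda}v^r,\qquad \bar v=v-v^\sharp-v^a_\ge,\qquad \bar c=\sqrt{(c^2)_<}\,.
\]
For large $\l$ we have $\bar c\approx1$. By Lemma~\ref{basic},
\begin{equation}\label{coef}
\begin{gathered}
|v^\sharp|\lesssim\al\min\{1,\Lambda^{-1}\},\qquad |\nabla(\bar v-v^\flat)|+|\dv\bar v|+|\p\bar c|+\l^{-1}|\nabla^2\bar c|\lesssim B,\\
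|\nabla v^\flat|+|\nabla\bar c|\lesssim\al\l^{\frac16},\qquad \l^{-1}|\p\nabla v^\flat|+\l^{-2}|\nabla^3v^\flat|\lesssim\kappa(\al+B).
\end{gathered}
\end{equation}
Let $\D=\p_t+\bar v\cdot\nabla$. Our model for the first two equations in \eqref{sys} is
\[
\cS(\phi,\psi)=\big(\D\phi+\bar c^2\psi,\ \ \D\psi+\Delta\phi+2\tr(\nabla\bar v\,\nabla^2\Delta^{-1}\psi)\big).
\]
Pairs are measured in the norm $\|(\phi,\psi)\|_{(\l)}=\l^s\|\phi\|_2+\l^{s-1}\|\psi\|_2$. We call a pair \emph{negligible} if this norm is $O(Ne_\l^*)$, where
\begin{equation}\label{N}
N=B+\kappa\al+\kappa^{-1}\al^2 .
\end{equation}

The high frequencies of the vorticity produce source terms in \eqref{sys} which are too rough for $H^s\times H^{s-1}$. These terms move with the fluid, so they can be removed by an elliptic correction.

\begin{prop}\label{red}
There is a pair $k$ in the range of $\bP$, with
\begin{equation}\label{k}
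\|k\|_{(\l)}\lesssim\al^2\l^{s-2},\qquad \l\|k_1\|_\infty+\|k_2\|_\infty\lesssim\al^2\l^{-\frac12},
\end{equation}
such that for $u=\bP(h,\theta)-k$ the pair $\tP(\cS u-V)$ is negligible. Here, with $w=\bP v^r$,
\begin{equation}\label{V}
\begin{aligned}
V_1&=-v^\sharp\cdot\nabla h_\ge-2\Delta^{-1}\tr(\nabla w\,\nabla^2h_<),\\
V_2&=-v^\sharp\cdot\nabla\theta_\ge-2\tr(\nabla v^\sharp\,Y_\ge)-2w\cdot\nabla\theta_< .
\end{aligned}
\end{equation}
In addition,
\begin{equation}\label{Vb}
\|u\|_{(\l)}\lesssim e_\l^*,\qquad \|\tP V\|_{(\l)}\lesssim\kappa^{-1}\al\,e_\l^* .
\end{equation}
\end{prop}

\begin{proof}
Since $\nabla\bar v=S-\nabla v^\sharp+Y_<$, the two components of $-\cS(h,\theta)$ are
\[
(v^\sharp+v^a_\ge)\cdot\nabla h+(c^2)_\ge\theta
\]
and
\[
(v^\sharp+v^a_\ge)\cdot\nabla\theta+\tr S^2+2\tr(\nabla v^\sharp\,Y)+\tr Y_\ge^2-\tr Y_<^2 .
\]
We apply $\tP$, which annihilates $\tr Y_<^2$. The terms $v^a_\ge\cdot\nabla h$, $(c^2)_\ge\theta$, $\tr Y_\ge^2$ and
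\[
v^a_\ge\cdot\nabla\theta=\dv(v^a_\ge\theta)-\theta_\ge\theta
\]
give negligible contributions. To see this we put a high frequency factor in $L^2$, using \eqref{env} and Lemma~\ref{basic}(c), and bound the other factor by $B$. When $v^\sharp$ multiplies a function $f_<$ we may replace it by $w$. Hence, up to negligible terms,
\begin{equation}\label{first}
\tP\cS(h,\theta)=\tP\big(f_1-v^\sharp\cdot\nabla h_\ge,\ f_2-v^\sharp\cdot\nabla\theta_\ge-2\tr(\nabla v^\sharp Y_\ge)-w\cdot\nabla\theta_<\big),
\end{equation}
where
\[
f_1=-w\cdot\nabla h_<,\qquad f_2=-\tr S^2-2\tr(\nabla w\,Y_<).
\]
Both $\l f_1$ and $f_2$ are $O(\al^2)$ in $L^2\cap L^4$. We set
\[
k=\bP\big(\Delta^{-1}f_2,\ c^{-2}f_1\big).
\]
Then \eqref{k} and the bound for $u$ follow, with the help of Bernstein's inequality.

Next we compute $\cS k$. By \eqref{sys}, \eqref{comm} and the $L^8$ bounds of Lemma~\ref{basic}(a), the functions
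\[
D_tS,\quad D_t\nabla w,\quad \l D_tw,\quad D_tY_<+\nabla^2h_<,\quad D_t\nabla h_<+\nabla(c^2\theta)_<
\]
are $O(\al^2)$ in $L^4$. Also $\|\nabla((c^2-1)\theta)_<\|_2\lesssim\al\l^{2-s}e_\l^*$ by \eqref{prod}, and $\|w\|_\infty\lesssim\al/\l$. Therefore
\[
\|D_tf_2-2\tr(\nabla w\,\nabla^2h_<)\|_2+\l\|D_t(c^{-2}f_1)-w\cdot\nabla\theta_<\|_2\lesssim\al^2\l^{2-s}e_\l^* .
\]
For $P=\bP$ or $P=\l^2\Delta^{-1}\bP$ we have
\[
\|\D Pf-PD_tf\|_2=\|[v\cdot\nabla,P]f-(v^\sharp+v^a_\ge)\cdot\nabla Pf\|_2\lesssim\kappa^{-1}\al\|f\|_{L^2\cap L^4}.
\]
Since $|\nabla c|\lesssim B$, we also have $\|\bar c^2k_2-\bP f_1\|_2\lesssim\l^{-2}\al^2B$. Finally $|\nabla\bar v|\lesssim(\al+B)\log\l$, so by \eqref{k} the last term in $\cS k$ is negligible. Altogether, up to negligible terms,
\[
\cS k=\bP\big(f_1+2\Delta^{-1}\tr(\nabla w\,\nabla^2h_<),\ f_2+w\cdot\nabla\theta_<\big).
\]
We subtract this from \eqref{first}. Since $\tP\cS\bP=\tP\cS$, we arrive at \eqref{V}.

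To bound $\tP V$ we decompose the acoustic factor in \eqref{V} into frequencies $\mu$. If $2^{-10}\l\le\mu\le2^{10}\l$, only frequencies $O(\l)$ of $v^\sharp$ contribute, and \eqref{coef} gives the bound $\kappa^{-1}\al e_\mu$. Otherwise $v^r$ enters at frequency comparable to $\max\{\l,\mu\}$, and Lemma~\ref{basic}(b) gives the bound
\[
\al\min\{(\mu/\l)^{2-s},(\l/\mu)^{s-1}\}\,e_\mu .
\]
Summation in $\mu$ yields \eqref{Vb}.
\end{proof}

\section{Strichartz estimates and applications}\label{secstr}

For the flat wave equation in the plane one has, see \cite{KT},
\begin{equation}\label{kt}
\|P_\l e^{\pm it|D|}f\|_{L^4L^\infty}\lesssim\l^{\frac34}\|f\|_2,\qquad\l\ge1 .
\end{equation}
For Lipschitz metrics there is a loss of $\frac1{12}$ derivatives.

\begin{theorem}[Tataru \cite{T}]\label{tat}
Let $L\ge1$ and $|I|\le L$. Let $g$ be a bounded, uniformly Lorentzian metric on $I\times\R^2$ with uniformly space-like time slices, such that $\|\p g\|_{L^1L^\infty}\le1$. Then for $\sigma>0$ and $\l\ge2$,
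\[
\|P_\l\p\phi\|_{L^4L^\infty}\lesssim\l^{\frac34}(\l L)^{\frac1{12}+\sigma}\big(\|\p\phi\|_{L^\infty L^2}+\|g^{ij}\p_i\p_j\phi\|_{L^1L^2}\big).
\]
\end{theorem}

The case $L=1$ is the estimate in \cite{T} for coefficients with one derivative in $L^1L^\infty$, combined with Bernstein's inequality. The general case follows by scaling.

\begin{corollary}
Assume that $\int_0^TB\,dt\le1$ and $\sup_{t,\mu}e_\mu\lesssim\al$. Let $L=\max\{1,\al^{-1}\}$. Then for large $\l$, $\sigma>0$ and $I\subset[0,T]$ with $|I|\le L$,
\begin{equation}\label{str}
\|(\nabla h_\l,Y_\l)\|_{L^4(I;L^\infty)}\lesssim\al\,\l^{\frac{11}6-s+\sigma}L^{\frac1{12}+\sigma}.
\end{equation}
\end{corollary}

\begin{proof}
We use Proposition~\ref{red} with $\kappa=2^{-10}$, so that $\bar v=v_<$ and
\[
|\p\bar v|+|\p\bar c|\lesssim(\al+B)\log\l .
\]
Commuting $P_\l$ with $\cS$, we find that $(\phi,\psi)=P_\l u$ solves
\begin{equation}\label{G}
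\D\phi+\bar c^2\psi=G_1,\qquad \D\psi+\Delta\phi=G_2,
\end{equation}
with
\[
\|(\nabla\phi,\psi)\|_{L^\infty L^2}+\|(\nabla G_1,G_2)\|_{L^1(I;L^2)}\lesssim\al\l^{1-s}\log\l .
\]
If $G=0$, then \eqref{G} is the wave equation $\D(\bar c^{-2}\D\phi)=\Delta\phi$, and $\p_t\phi=-\bar v\cdot\nabla\phi-\bar c^2\psi$. We split $I$ into $O(\log\l)$ intervals on which $\p\bar v$ and $\p\bar c$ are small in $L^1L^\infty$. On each of them the usual energy estimate and Theorem~\ref{tat} apply to the homogeneous equation.

Duhamel's formula then bounds $\tP(\nabla\phi,\ \bar v\cdot\nabla\phi+\bar c^2\psi)$ by the right side of \eqref{str}, the logarithms being absorbed in $\l^\sigma$. For our pair $\tP$ acts as the identity on this expression, so the same bound holds for $(\nabla\phi,\psi)$. The contribution of $k$ is controlled by \eqref{k}, and $\|Y_\l\|_\infty\lesssim\|\theta_\l\|_\infty$.
\end{proof}

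We now state the energy estimate. Its proof occupies the last two sections.

\begin{prop}\label{energy}
For every $\eta>0$ there are $\l_0$ and $\eta'\in(0,1)$ with the following property. Assume that
\begin{equation}\label{small}
\int_0^T(B+\al^{\frac32})\,dt\le\eta',
\end{equation}
and in case (S) that $\al\le\eta'$. Then
\begin{equation}\label{key}
\sup_te_\l(t)\le Ce_\l(0)+\eta\sup_te_\l^*(t),\qquad\l\ge\l_0 .
\end{equation}
\end{prop}

Let $\bar e_\l=\sup_te_\l(t)$. For small $\eta$ the last term in \eqref{key} can be absorbed, in two ways. Taking $\ell^2$ norms we get
\begin{equation}\label{l2}
\|\bar e\|_{\ell^2}\le C\big(\|e(0)\|_{\ell^2}+\|\bar e\|_{\ell^2(\l<\l_0)}+\eta\al\big),
\end{equation}
with $C$ independent of $\eta$. We also have the frequency envelope bound
\begin{equation}\label{fe}
\bar e_\l\lesssim d_\l:=\al\l^{-\frac\delta2}+\sum_\mu\min\Big\{\frac\mu\l,\frac\l\mu\Big\}^{\frac\delta2}e_\mu(0).
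\end{equation}
Indeed $Q=\sup_\l\bar e_\l/d_\l$ is finite, and $e_\l^*\le C(1+Q)d_\l$. Using \eqref{amp} for $\l<\l_0$ and \eqref{key} otherwise, we obtain $Q\le C(\l_0)+C\eta(1+Q)$.

Differences of solutions are estimated by Yudovich's argument.

\begin{lemma}\label{diff}
Let $(h,v)$ and $(h',v')$ be solutions in the class \eqref{class}. Assume that $\nabla h,Y\in L^1L^\infty$, $\omega\in L^\infty$, and $\|(h'-h,v'-v)(0)\|_2\le1$. Then, with $C$ depending only on $T$ and on these norms,
\[
\|(h'-h,v'-v)\|_{L^\infty L^2}\le C\|(h'-h,v'-v)(0)\|_2^{1/C}.
\]
\end{lemma}

\begin{proof}
The differences $\dot h=h'-h$ and $\dot v=v'-v$ belong to $L^\infty H^1$, with time derivatives in $L^\infty L^2$. They solve
\[
D_t'\dot h+c'^2\dv\dot v=-\dot v\cdot\nabla h-(c'^2-c^2)\theta,\qquad D_t'\dot v+\nabla\dot h=-\dot v\cdot\nabla v .
\]
So $E=\int c'^{-2}\dot h^2+|\dot v|^2\,dx$ satisfies
\[
\frac{dE}{dt}\lesssim\|(\nabla h,Y,\theta')\|_\infty E+\int|S||\dot v|^2\,dx .
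\]
Since $\|S\|_p\lesssim p$ for $p\ge2$ and $\dot v$ is bounded, the last term is $O(pE^{1-1/p})$. With $p=2+|\log E|$ we get $dE/dt\le a(t)E(2+|\log E|)$, where $a\in L^1$. Osgood's lemma concludes the proof.
\end{proof}

Recall that an $H^k$ solution, $k\ge3$, can be continued as long as $\rho,\rho^{-1}$ are bounded and $\nabla(h,v)\in L^1L^\infty$, see \cite{M}. We have
\[
\|\nabla v\|_\infty\lesssim B+(1+\|\omega\|_{L^2\cap L^\infty})\log(2+\|v\|_{H^3}).
\]
By the argument of Beale-Kato-Majda \cite{BKM} and \eqref{vort}, such a solution can therefore be continued as long as $\int B\,dt$ is finite.

\begin{proof}[Proof of Theorem~\ref{main}]
First let the data be smooth. We take $\al=4M$, fix $\eta$ so that \eqref{l2} and \eqref{fe} hold, and decrease $\eta'$ so that \eqref{small} implies $\exp\int\|\theta\|_\infty\le2$ and $\int\|\nabla h\|_\infty\le M/2$. As a bootstrap assumption, let the solution have amplitude $\al$ and satisfy \eqref{small} on $[0,T]$, where $T\le1$.

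Integration along particle paths and \eqref{vort} give
\[
(2M)^{-1}\le\rho\le2M,\qquad\|v\|_\infty\le\|v_0\|_\infty+M/2,\qquad\|\omega\|_{L^2\cap L^\infty}\le2\|\omega_0\|_{L^2\cap L^\infty}.
\]
By \eqref{fe}, $(h,\theta)$ is bounded in $H^s\times H^{s-1}$. Its time derivative is bounded in $L^2\times H^{-1}$. By interpolation, its norm in $H^{11/6}\times H^{5/6}$ changes by $O(T^a)$ for some $a>0$. Summing \eqref{str} with $\sigma<s-\frac{11}6$, and using \eqref{amp} for bounded $\l$, we get $\|B\|_{L^4}\lesssim1$. Hence $\int B\,dt\lesssim T^{3/4}$. For $T\le T(M)$ all the bootstrap assumptions are strictly improved. So the solution exists on $[0,T(M)]$ and obeys these bounds.

General data are approximated by $P_{<n}h_0$ and $P_{<n}(\chi(x/n)v_0)$, where $\chi\in C_c^\infty$ equals $1$ near the origin. Since $v_0\nabla(\chi(x/n))$ is bounded in $H^1\cap L^\infty$, these satisfy the hypotheses with $M$ replaced by $CM$. By the proof of \eqref{prod}, their envelopes are $O(d_\l)$.

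The corresponding solutions are bounded in $L^\infty C^{5/6}$, with time derivatives bounded in $L^\infty L^2$. A subsequence converges locally uniformly to a solution, which inherits \eqref{amp}, \eqref{fe} and the bound for $(\nabla h,Y)$ in $L^4L^\infty$. Each $(h_\l,\theta_\l)$ is continuous in time with values in $L^2$, and $d_\l\in\ell^2$. Hence $(h,\theta)\in C(H^s\times H^{s-1})$.

Lemma~\ref{diff} gives uniqueness. For a convergent sequence of data it also gives $L^2$ convergence of the solutions, and hence convergence of each dyadic piece. The envelopes converge in $\ell^2$, so by \eqref{fe} the high frequency tails are uniformly small. This proves continuous dependence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{long}]
Approximating the data by $P_{<n}(h_0,v_0)$ and passing to the limit as above, we may assume that they are smooth. Let $\al=A\epsilon$, with $A$ a large constant. The range of $\gamma$ is open, so it suffices to reach the time $\al^{-\gamma}$, and we may take $\gamma\ge1$. Assume that on $[0,T]$, $T\le\al^{-\gamma}$, we are in case (S) and \eqref{small} holds.

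Conservation of the physical energy gives $\|(h,v)\|_2\lesssim\epsilon$, which controls the frequencies $\l<\l_0$. By \eqref{vort} we have $\|\omega\|_{L^2\cap L^\infty}\lesssim\epsilon$. From \eqref{l2} and $\|v\|_\infty\lesssim\|v\|_2+\|\nabla v\|_{12}$ we get
\[
\|\bar e\|_{\ell^2}+\|v\|_{L^2\cap L^\infty}+\|\omega\|_{L^2\cap L^\infty}\le C(\l_0)\epsilon+C\eta\al .
\]
Choosing first $\eta$ small and then $A$ large, we improve the amplitude to $\al/2$.

It remains to improve \eqref{small}. Since $T\al^{3/2}\le\al^{1/4}$, only $B$ has to be considered.

{\bf Case 1}, $\l\le\al^{-1/2}$. We cover $[0,T]$ by $O(\al^{1-\gamma}\l)$ intervals of length at most $(\al\l)^{-1}$. The functions $\nabla h_\l$ and $Y_\l$ are obtained from $Z^\pm_\l$ by bounded Fourier multipliers. By \eqref{flat} and \eqref{kt}, their $L^4L^\infty$ norm on each interval is $O(\al\l^{7/4-s})$. H\"older's inequality gives
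\[
\|(\nabla h_\l,Y_\l)\|_{L^1L^\infty}\lesssim\al^{\frac54-\gamma}\l^{2-s}.
\]

{\bf Case 2}, $\l>\al^{-1/2}$. We use $O(\al^{1-\gamma})$ intervals of length at most $\al^{-1}$. By \eqref{str},
\[
\|(\nabla h_\l,Y_\l)\|_{L^1L^\infty}\lesssim\al^{\frac76-\gamma-\sigma}\l^{\frac{11}6-s+\sigma}.
\]

Both sums are dominated by $\l\approx\al^{-1/2}$, so
\begin{equation}\label{Bsmall}
\int_0^TB\,dt\lesssim\al^{\frac14+\frac s2-\gamma-2\sigma}.
\end{equation}
For small $\sigma$ the exponent is positive, and the bootstrap closes if $\epsilon$ is small. Persistence of $H^k$ regularity follows from the continuation criterion and uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{limit}]
On $[0,T_0]$ the functions $v^\epsilon$ are bounded in $L^\infty(H^1\cap L^\infty)$. Their vorticities are bounded in $L^\infty(L^2\cap L^\infty)$ and solve $\p_t\omega^\epsilon+\dv(v^\epsilon\omega^\epsilon)=0$. Along a subsequence, $v^\epsilon$ converges weakly-$*$ in $L^\infty H^1$ and $\omega^\epsilon$ converges strongly in $CH^{-1}_{loc}$. So the vorticity equation passes to the limit. By \eqref{Bsmall}, $\dv v^\epsilon\to0$ in $L^1L^\infty$. Every limit is thus a finite energy solution of \eqref{inc} with bounded vorticity and data $\omega_0$, and it is unique by \cite{Y}.
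\end{proof}

\section{Half-waves and Doppler localization operators}\label{secdop}

We return to the setting of Proposition~\ref{red}. For a symbol $a(x,\xi)$ on $|\xi|\approx\l$, the notation $a=O(A)$ means that $|\nabla_\xi^ja|\lesssim_jA\l^{-j}$ for all $j$. No regularity in $x$ is implied.

If $a=O(A)$ is supported in $|\xi|\approx\l$, then the kernel of $\Op(a)=a(x,D)$ is $O(A\l^2(1+\l|x-y|)^{-10})$, so $\Op(a)$ has norm $O(A)$ on $L^2$. Let $a(x,\xi)$ and $n(\xi)$ be two such symbols of size $O(1)$, and let $f=f(x)$. Taylor's formula in the kernels gives, in operator norm,
\begin{equation}\label{calc}
\begin{aligned}
\Op(a)f&=\Op(fa)+O(\l^{-1}\|\nabla f\|_\infty)\\
&=\Op(fa-i\nabla f\cdot\nabla_\xi a)+O(\l^{-2}\|\nabla^2f\|_\infty),\\
n(D)\Op(a)&=\Op(na-i\nabla_\xi n\cdot\nabla a)+O(\l^{-2}A)\qquad\text{if }\nabla^2a=O(A).
\end{aligned}
\end{equation}

Up to terms controlled by $B$, the Hamilton field of the forward half-wave is
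\[
H=\D+\bar c\,\hat\xi\cdot\nabla-(\p_jv^\flat\cdot\xi)\,\p_{\xi_j}.
\]
It changes the frequency at the rate
\begin{equation}\label{Hxi}
H|\xi|=-\Sigma|\xi|,\qquad\Sigma=\hat\xi_i\hat\xi_j\,\p_iv^\flat_j ,
\end{equation}
and $\Sigma$ may be as large as $\al\log\l$. We replace $|\xi|$ by a symbol of the form
\[
\beta(t,x,\xi)=X_0(t,x)|\xi|+X'(t,x)\cdot\xi,\qquad X=(X_0,X')\in\R\times\R^2 .
\]
In the rest of this section $\eta\in(0,\frac14)$ is fixed, and in case (S) $\al$ is small depending on $\eta$. Implicit constants may depend on $\eta$, while constants denoted by $C$ do not.

\begin{lemma}\label{dop}
There is a function $X$ such that
\begin{equation}\label{X}
|X-(1,0)|\le\min\{\eta,C\al\},\qquad|\nabla X|\lesssim\al\l^{\frac16},\qquad|\nabla^2X|\lesssim\l N,
\end{equation}
and $H\beta=O(\l N)$ for $|\xi|\approx\l$.
\end{lemma}

\begin{proof}
For $y\in\R^2$ let $K(y)$ be the infinitesimal Lorentz boost
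\[
K(y)(X_0,X')=(y\cdot X',\,X_0\,y).
\]
Let $y_\nu=v_\nu/\bar c$, so that $|y_\nu|\le C\al\nu^{-5/6}$. We define
\[
X=\prod_{\nu_0\le\nu<\Lambda}\big(I+K(y_\nu)\big)\,(1,0),
\]
with higher frequencies to the left. In case (S) we take $\nu_0=1$. In case (L) we take $\nu_0$ large depending on $\eta$. This gives the first bound in \eqref{X}. By Lemma~\ref{basic} and \eqref{coef},
\[
\sum_{\nu<\Lambda}|\nabla y_\nu|\lesssim\al\l^{\frac16},\qquad\sum_{\nu<\Lambda}|\nabla^2y_\nu|\lesssim\Lambda\al+\l B+\al^2\l^{\frac13},
\]
and the other two bounds follow by the product rule.

When a derivative falls on the factor with index $\nu$, the product to its left is $I+O(\al\nu^{-5/6})$, and the vector to its right is $X+O(\al\nu^{-5/6})$. Moreover
\[
\p y_\nu=\bar c^{-1}\p v_\nu+O(\al\nu^{-\frac56}B),\qquad|\p v_\nu|\lesssim\al+B .
\]
The errors are therefore summable in $\nu$, and
\begin{equation}\label{dX}
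\p X=\bar c^{-1}K(\p v^\flat)X+O(N).
\end{equation}
Here we have added in the frequencies $\nu<\nu_0$. They occur only in case (L), where they contribute $O(1+B)=O(N)$.

By Lemma~\ref{basic}(a) we have $\D v^\flat=O(B+\al^2)$, because
\[
|(v-\bar v)\cdot\nabla v^\flat|\lesssim\al\Lambda^{-\frac56}\cdot\al\Lambda^{\frac16}
\]
if $\Lambda>1$, while $v^\flat=0$ otherwise. So $\D X=O(N)$. Set $a=\hat\xi\cdot\nabla v^\flat$. Then \eqref{dX} gives
\[
(\D+\bar c\,\hat\xi\cdot\nabla)\beta=|\xi|\,a\cdot X'+X_0\,a\cdot\xi+O(\l N)=|\xi|\,a\cdot\nabla_\xi\beta+O(\l N).
\]
On the other hand, as in \eqref{idea},
\[
\p_jv^\flat\cdot\xi=|\xi|a_j+(\p_jv^\flat_k-\p_kv^\flat_j)\xi_k .
\]
The terms containing $a$ cancel in $H\beta$. Since $\nabla_\xi\beta=X_0\hat\xi+X'$, antisymmetry leaves
\[
H\beta=-(\p_jv_k^\flat-\p_kv_j^\flat)\,\xi_kX'_j+O(\l N).
\]
The first term is $O(\l\al^2)$, as $|P_{<\Lambda}\omega|\lesssim\al$ and $|X'|\lesssim\al$.
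\end{proof}

We use $\beta$ to localize the forward half-wave. The principal part of $\cS-\D$ is the matrix $\mathcal A$ below, with left eigenvectors $\ell_\pm$:
\[
\mathcal A=\begin{pmatrix}0&\bar c^2\\-|\xi|^2&0\end{pmatrix},\qquad\ell_\pm=(\pm i|\xi|,\ \bar c),\qquad\ell_\pm\mathcal A=\pm i\bar c|\xi|\,\ell_\pm .
\]
We define
\[
b=\varphi\Big(\frac\beta\l\Big)\Big(\frac\beta{|\xi|}\Big)^{\frac32},\qquad q=\frac{\Sigma}{4i\bar c|\xi|},\qquad m=b\,(\ell_++q\,\ell_-).
\]
These choices have the following roles. The power $\frac32$ corresponds to the conservation of wave action \cite{BG}, and $q$ removes the coupling with the backward half-wave. The symbol $m$ is supported in $\l/4\le|\xi|\le4\l$, so $\Op(m)=\Op(m)\tP$.

\begin{prop}\label{half}
Let $z=\l^{s-1}\Op(m)u$, with $u$ as in Proposition~\ref{red}. If $\l$ is large depending on $\eta$, then
\begin{equation}\label{coer}
\|z-\l^{s-1}(i|D|h_\l+\bar c\,\theta_\l)\|_2\le C\min\{\eta,\al\}\,e_\l^*,
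\end{equation}
and
\begin{equation}\label{dz}
\frac d{dt}\|z\|_2^2=2\l^{s-1}\operatorname{Re}\langle\Op(m)V,z\rangle+O(N(e_\l^*)^2).
\end{equation}
\end{prop}

\begin{proof}
For a row symbol we write $(m_1,m_2)=O(A)$ if $m_1=O(\l A)$ and $m_2=O(A)$. By \eqref{coef},
\begin{equation}\label{q}
q=O(\al\l^{-\frac56}),\qquad\p q=O(N),\qquad\nabla^2q=O(\l N).
\end{equation}
Together with \eqref{X} this gives $\nabla^2m=O(\l N)$ and
\begin{equation}\label{m0}
m=\varphi(|\xi|/\l)\,\ell_++O(\min\{\eta,\al\}),
\end{equation}
the last bound with constants independent of $\eta$. Now \eqref{coer} follows from \eqref{m0} and \eqref{k}.

Consider the half-wave operator $\mathcal L=\D+i\bar c|D|\bP$. We expand $\mathcal L\Op(m)$ and $\Op(m)\cS$ by \eqref{calc}. For the transport term and for $|D|\bP$ we use the second order formulas, and for the other terms the first order one. By \eqref{coef} the remainders are $O(N)$, and $\nabla\bar v$ may be replaced by $\nabla v^\flat$. Hence
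\[
\l^{s-1}\|(\mathcal L\Op(m)-\Op(m)\cS-\Op(R))u\|_2\lesssim N\|u\|_{(\l)},
\]
where
\[
R=m\,(i\bar c|\xi|-\mathcal A)+Hm-(0,\,2\Sigma m_2).
\]

By Lemma~\ref{dop} and \eqref{Hxi},
\[
Hb=\tfrac32\Sigma b+O(N),\qquad H\ell_+=(-i\Sigma|\xi|,0)+O(N).
\]
By \eqref{q} and $|\nabla v^\flat|\lesssim\al\l^{1/6}$, the contributions of $bq\ell_-$ to the last two terms of $R$ are $O(N)$. Therefore
\[
R=2i\bar c|\xi|\,bq\,\ell_-+\tfrac32\Sigma b\,\ell_+-\Sigma b\,(i|\xi|,2\bar c)+O(N).
\]
Since $(i|\xi|,2\bar c)=\frac32\ell_++\frac12\ell_-$, the explicit terms cancel, and $R=O(N)$. By Proposition~\ref{red},
\[
\|\mathcal Lz-\l^{s-1}\Op(m)V\|_2\lesssim Ne_\l^* .
\]
Finally, both $\dv\bar v$ and the commutator $[\bar c,|D|\bP]$ are $O(B)$, so
\[
\frac d{dt}\|z\|_2^2=2\operatorname{Re}\langle\mathcal Lz,z\rangle+O(B\|z\|_2^2).
\]
This proves \eqref{dz}.
\end{proof}

\section{Proof of the energy estimate \eqref{key}}\label{seckey}

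In case (L) the term containing $V$ in \eqref{dz} can be bounded directly. In case (S) a direct bound would allow the energy to grow at the rate $\al$ or faster, so we need a cancellation. The main part of this term is twice the trilinear expression
\[
\mathcal T=\l^{2s-2}\int|D|P_\l V_1\ |D|h_\l+P_\l V_2\ \theta_\l\ dx .
\]

\begin{prop}\label{tri}
In case (S) there is a real function $\mathcal C(t)$ such that
\[
|\mathcal C|\lesssim\al\,(e_\l^*)^2,\qquad\Big|\mathcal T-\frac{d\mathcal C}{dt}\Big|\lesssim\kappa^{-1}\al^2(e_\l^*)^2 .
\]
\end{prop}

\begin{proof}
For a vector valued symbol $n$ let
\[
\Gamma_n(a,f,g)=(2\pi)^{-4}\iint\hat a(\xi-\zeta)\cdot n(\xi,\zeta)\,\hat f(\zeta)\,\overline{\hat g(\xi)}\,d\xi\,d\zeta .
\]
We say that $n$ has size $A$ if $n=\sum_jn_j(\xi)n_j'(\zeta)$ with $\sum_j\|n_j\|_\infty\|n_j'\|_\infty\lesssim A$. Then
\begin{equation}\label{Gb}
|\Gamma_n(a,f,g)|\lesssim A\|a\|_\infty\|f\|_2\|g\|_2 .
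\end{equation}
A symbol supported in $|\xi|\approx|\zeta|\approx\l$, which is bounded and smooth on the scale $\l$, has size $1$. This follows by expanding it in a Fourier series.

For two signs $\pm$ and $\pm'$ let $\Phi=\pm|\xi|\mp'|\zeta|$. We have the identity
\begin{equation}\label{ibp}
\begin{split}
\Gamma_{i\Phi n}(a,f,g)=\ &\frac d{dt}\Gamma_n(a,f,g)-\Gamma_n(\p_ta,f,g)\\
&-\Gamma_n(a,(\p_t\pm'i|D|)f,g)-\Gamma_n(a,f,(\p_t\pm i|D|)g).
\end{split}
\end{equation}
We will apply it with $f$ and $g$ frequency localized pieces of $Z^{\pm'}$ and $Z^\pm$, noting that $|D|h$ and $\theta$ are linear combinations of $Z^+$ and $Z^-$. We split $\mathcal T$ according to the frequency $\mu$ of the acoustic factor in \eqref{V}.

{\bf Case 1}, $2^{-10}\l\le\mu\le2^{10}\l$. This range contains the resonances $|\xi|=|\zeta|$. Let $\chi$ be the radial symbol of the sum of these $P_\mu$. The contribution to $\l^{2-2s}\mathcal T$ is
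\[
\Gamma_{-i\zeta r_1}(v^\sharp,|D|h,|D|h)+\Gamma_{-i\zeta r_2}(v^\sharp,\theta,\theta),
\]
where
\[
r_1=\varphi^2\Big(\frac{|\xi|}\l\Big)\chi(\zeta)\frac{|\xi|}{|\zeta|},\qquad r_2=\varphi^2\Big(\frac{|\xi|}\l\Big)\chi(\zeta)\Big(\frac{2\,\xi\cdot\zeta}{|\zeta|^2}-1\Big).
\]
Both terms are real. We average each with its complex conjugate, exchanging $\xi$ and $\zeta$ in the latter. Since $\dv v^\sharp=0$, we have $\widehat{v^\sharp}(\xi-\zeta)\cdot\xi=\widehat{v^\sharp}(\xi-\zeta)\cdot\zeta$. So the effect is to replace $r_j$ by
\[
\tfrac12\big(r_j(\xi,\zeta)-r_j(\zeta,\xi)\big).
\]

This symbol vanishes when $|\xi|=|\zeta|$. It is thus $|\xi|-|\zeta|$ times a smooth symbol of size $\l^{-1}$. For each of the four choices of signs we therefore obtain a term $\Gamma_{i\Phi n}(v^\sharp,Z^{\pm'},Z^\pm)$, where $n$ has size $1$ and is supported in $|\xi|\approx|\zeta|\approx\l$.

Only the frequencies $\Lambda\le\nu\lesssim\l$ of $v^r$ contribute. By Lemma~\ref{basic}(b), their sum $a$ satisfies
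\[
\|a\|_\infty\lesssim\al\min\{1,\Lambda^{-1}\},\qquad\|\p_ta\|_\infty\lesssim\al^2\log\kappa^{-1}.
\]
Now we use \eqref{ibp}, \eqref{Gb} and \eqref{flat}. After multiplication by $\l^{2s-2}$, the term under the time derivative is $O(\al(e_\l^*)^2)$, and the others are bounded by
\[
\big(\al^2\log\kappa^{-1}+\al\Lambda^{-1}\cdot\al\l\big)(e_\l^*)^2\lesssim\kappa^{-1}\al^2(e_\l^*)^2 .
\]

{\bf Case 2}, $\mu<2^{-10}\l$ or $\mu>2^{10}\l$. Here $v^r$ enters at frequencies comparable to $\nu=\max\{\l,\mu\}$. The corresponding piece $a$ satisfies
\[
\|a\|_\infty\lesssim\al\nu^{-1},\qquad\|\p_ta\|_\infty\lesssim\al^2 .
\]
We write a derivative falling on $a$ as $i(\xi-\zeta)$. Then each term in \eqref{V} gives forms $\Gamma_{n'}(a,Z_\mu^{\pm'},Z_\l^\pm)$ with $n'$ of size $\mu$.

Expanding in a geometric series in the ratio of the smaller to the larger of $|\xi|$ and $|\zeta|$, we see that $1/\Phi$ has size $\nu^{-1}$. Hence $n'=i\Phi n$ with $n$ of size $\mu/\nu$. We apply \eqref{ibp} and \eqref{flat} again, and multiply by $\l^{2s-2}$. The term under the time derivative is $O(\al J_\mu)$ and the others are $O(\al^2J_\mu)$, where
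\[
J_\mu=\frac\mu\nu\Big(\frac\l\mu\Big)^{s-1}e_\mu^*e_\l^*=\min\Big\{\Big(\frac\mu\l\Big)^{2-s},\Big(\frac\l\mu\Big)^{s-1}\Big\}e_\mu^*e_\l^* .
\]
Since $\delta<2-s<s-1$, we have $\sum_\mu J_\mu\lesssim(e_\l^*)^2$.

We let $\mathcal C$ be the real part of the sum of all the terms under the time derivative.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{energy}]
We construct a function $E_\l$ with
\begin{equation}\label{dE}
\Big|\frac{dE_\l}{dt}\Big|\lesssim(B+\al^{\frac32})(e_\l^*)^2 .
\end{equation}
In case (L) we have $N\approx1+B$. By \eqref{dz} and \eqref{Vb} we may take $E_\l=\|z\|_2^2$.

In case (S) we choose $\kappa\approx\al^{1/2}$, so that $N\approx B+\al^{3/2}$ by \eqref{N}. We have $\bar c=1+O(\al)$, and $h$, $\theta$, $V$ are real. Hence \eqref{coer}, \eqref{m0} and \eqref{Vb} give
\[
\l^{s-1}\operatorname{Re}\langle\Op(m)V,z\rangle=\mathcal T+O(\kappa^{-1}\al^2(e_\l^*)^2).
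\]
By \eqref{dz} and Proposition~\ref{tri}, \eqref{dE} holds for $E_\l=\|z\|_2^2-2\mathcal C$.

In both cases $\l^{s-1}\|i|D|h_\l+\bar c\,\theta_\l\|_2\approx e_\l$, because $|D|h_\l$ and $\bar c\,\theta_\l$ are real. Let $\l$ be large, and in case (S) let $\al$ be small, depending on $\eta$. Then \eqref{coer} and the bound for $\mathcal C$ yield
\[
C^{-1}e_\l^2-C\eta^2(e_\l^*)^2\le E_\l\le Ce_\l^2+C\eta^2(e_\l^*)^2 .
\]
We integrate \eqref{dE} and use \eqref{small}, with $\eta'$ small depending on $\eta$. This gives
\[
\sup_te_\l(t)^2\le Ce_\l(0)^2+C\eta^2\sup_te_\l^*(t)^2 .
\]
Since $C$ does not depend on $\eta$, we obtain \eqref{key} after renaming $\eta$.
\end{proof}

\end{document}
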